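\documentclass[12pt]{amsart}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[utf8]{inputenc}
\usepackage[colorlinks,linkcolor=black,citecolor=black]{hyperref}
\numberwithin{equation}{subsection}

\newcommand{\BC}{\mathbb{C}}
\newcommand{\BG}{\mathbb{G}}
\newcommand{\BL}{\mathbb{L}}
\newcommand{\BP}{\mathbb{P}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\BT}{\mathbb{T}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\CJ}{\mathcal{J}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\Fc}{\mathfrak{c}}
\newcommand{\Fg}{\mathfrak{g}}
\newcommand{\Fj}{\mathfrak{j}}
\newcommand{\Ft}{\mathfrak{t}}
\newcommand{\RD}{\mathrm{D}}
\newcommand{\RJ}{\mathrm{J}}
\newcommand{\RV}{\mathrm{V}}
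\newcommand{\SH}{\mathsf{H}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\bs}{\backslash}
\newcommand{\rs}{\mathrm{rs}}
\newcommand{\ur}{\mathrm{ur}}
\newcommand{\tors}{\mathrm{tors}}
\newcommand{\ud}{\,\mathrm{d}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\eu}{eu}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\vol}{vol}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{defin}[thm]{Definition}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

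\begin{document}

\title[The fundamental lemma for graded Lie algebras]{Langlands duality and the fundamental lemma for graded Lie algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove a fundamental lemma, in large residue characteristic, for the regular semisimple elements of every unramified cyclically graded $p$-adic Lie algebra, and in particular for the tangent spaces of quasi-split symmetric spaces. It states that a finite Fourier transform exchanges the orbital integrals of a group and of its Langlands dual. The proof takes place over the given $p$-adic field, and it contains the classical fundamental lemma as a special case.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{sec:intro}

Endoscopy on $p$-adic Lie algebras rests on the fundamental lemma. J.-L. Waldspurger deduced from it that smooth transfer exists and commutes with the Fourier transform (\cite{Wal97}), and D. Kazhdan and Y. Varshavsky showed that this compatibility gives the lemma back (\cite{KV}). Over $\BR$, C. Chen and Z. Luo prove the compatibility without leaving the local field (\cite{CL}), and they contrast their argument with the $p$-adic one. Indeed the proofs of the fundamental lemma by B.-C. Ng\^o (\cite{Ngo}) and by M. Groechenig, D. Wyss and P. Ziegler (\cite{GWZ}) work over global function fields, and the result is carried to characteristic zero afterwards (\cite{Wal06}).

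Relative trace formulas require analogous identities on the tangent space of a symmetric space, and much less is known about these. S. Leslie has developed endoscopy for symmetric varieties (\cite{Les24}) and has proved the fundamental lemma for $\mathrm{U}_n\times\mathrm{U}_n\bs\mathrm{U}_{2n}$ (\cite{Les25}). Recently T. Hameister and S. Leslie proved it for $\GL_n(F')\bs\mathrm{U}_{2n}$, with $F'/F$ unramified quadratic, by extending the method of Ng\^o (\cite{HL}). We know of no earlier result that treats symmetric spaces of all types.

In this paper we prove a fundamental lemma for every cyclic grading in which the graded piece under consideration contains regular semisimple elements. Gradings of order two give the quasi-split symmetric spaces, and gradings of higher order give Vinberg representations (\cite{RLYG}). The statement is symmetric in a group and its dual. The proof uses neither a trace formula, nor the decomposition theorem, nor a change of characteristic, nor any known case of the lemma.

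We begin with the notation needed for the statement.

\subsubsection{Notation and conventions}

Let $F$ be a finite extension of $\BQ_p$, with ring of integers $\CO$, residue field $k$ of order $q$, and absolute Galois group $\Gamma$. Let $G$ be a pinned reductive group over $\CO$, with Lie algebra $\Fg$, maximal torus $\BT$, cocharacter lattice $\Lambda$, roots $\Phi$ and Weyl group $W$. Let $\check G$ be the pinned reductive group \emph{over $\CO$} with the dual root datum. Objects attached to $\check G$ carry a check.

Fix an integer $m\geq1$, a number $r\in\frac1m\BZ$, and an action $\vartheta$ of $\mu_m$ on $G$ preserving the pinning. It induces an action on $\check G$. We assume that no nonzero central cocharacter of $G$ is fixed by both $\Gamma$ and $\mu_m$; this is automatic if $G$ is semisimple. Let $\Omega\subset\GL(\Lambda)$ be the finite group generated by $W$, $\Gamma$ and $\mu_m$, and set
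\[
N=2|\Omega|,\qquad M=mN,\qquad d=rM.
\]
The group $\mu_M$ acts on $G$ and $\check G$ by $\zeta\mapsto\vartheta(\zeta^N)$.

Fix an $\Omega$-invariant positive definite integral form on $\Lambda$, viewed as a map $\iota:\Lambda\to\check\Lambda$. \emph{Throughout, $p$ is larger than a bound that depends only on the root datum, $\Omega$, $m$ and $\iota$}; the conditions are listed in Subsection \ref{subsec:centralizers}. Then $\iota$ identifies $\Ft=\Lie\BT$ with $\check\Ft$, and $\Fc=\Ft/W$ with $\check\Fc$. Let $\chi:\Fg\to\Fc$ be the Chevalley map, and let $\epsilon$ be the Kostant section, so that $\Ad(\rho^\vee(z))\epsilon(z\cdot a)=z\,\epsilon(a)$ for $z\in\BG_m$. Set
\[
\Fc_r=\{a\in\Fc\mid \vartheta(\zeta^N)a=\zeta^d\cdot a\text{ for all }\zeta\in\mu_M\},
\]
and let $\Fc_r^\rs$ be its intersection with the regular semisimple locus of $\Fc$.

\subsubsection{Orbital integrals}

A \emph{grading} is a homomorphism $\theta:\mu_M\to G\rtimes\mu_M$ over $\CO$ that splits the projection. Let $\Theta$ be a set of representatives for the finitely many $G(\CO)$-conjugacy classes of gradings. A grading determines a decomposition $\Fg=\bigoplus_{i\in\BZ/M}\Fg_i$, where $\theta(\zeta)$ acts by $\zeta^i$ on $\Fg_i$. The centralizer $G^\theta\subset G$ acts on $\Fg_d$, and $\chi(\Fg_d)\subset\Fc_r$. If $G$ is adjoint, the degree one part of any $\BZ/m$-grading of $\Fg$ over $\CO$ is such a space $\Fg_d$, with $r=1/m$ and a suitable $\vartheta$. Gradings of order $M$ are needed because they appear on the dual side.

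Let $X\in\Fg_d(F)$ be regular semisimple in $\Fg$. Let $T_X$ be its centralizer in $G$, with Lie algebra $\bigoplus_i\Ft_i$, and let $S_X=T_X\cap G^\theta$. We give $\Fg_i(\CO)$ and $G^\theta(\CO)$ volume one. We give $\Ft_i(F)$ the measure defined by a top form generating the dual of the determinant of the degree $i$ part of $X_*(T_X)\otimes\bar\CO$. The measure on $\Ft_0(F)$ defines one on $S_X(F)$, the counting measure if $S_X$ is finite. Let $\delta_i(X)$ be the modulus of $\ad X:\Fg_i/\Ft_i\to\Fg_{i+d}/\Ft_{i+d}$, and set
\begin{equation}\label{eq:orbital}
\RD(X)=\prod_{i=0}^{M-1}\delta_i(X)^{\frac12-\frac iM},\qquad
\RJ(\theta,X)=\int_{S_X(F)\bs G^\theta(F)}(\RD\cdot\mathbf 1_{\Fg_d(\CO)})(g^{-1}Xg)\ud\bar g.
\end{equation}
The orbit is closed, so the integral converges. For the degree one part of a $\BZ/m$-grading, $\RD$ is $G^\theta(F)$-invariant and \eqref{eq:orbital} is the usual normalized orbital integral. In that case $\RD$ is the square root of the absolute value of the Weyl discriminant if $m=1$, and its fourth root if $m=2$.

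\subsubsection{The duality theorem}

Since $d$ is even, $\theta_0(\zeta)=(2\rho^\vee)(\zeta^{d/2})\rtimes\zeta$ is a grading, which we take in $\Theta$. For $a\in\Fc_r^\rs(F)$ the element $\epsilon(a)$ has degree $d$ for $\theta_0$. Let $T_a$ be its centralizer, on which $\mu_M$ acts through $\theta_0$. Let $\Lambda_a=X_*(T_a)$, let $S_a=T_a^{\mu_M}$, and let $S_a^0$ be the identity component of $S_a$. Put
\[
\Pi=\mu_M(\bar F)\rtimes\Gamma,\qquad \wt\SH(a)=H^1(\Pi,T_a(\bar F)).
\]
We call $a$ \emph{elliptic} if $\Lambda_a^\Pi=0$. Let $(\theta,X)$ be a pair as above with $\chi(X)=a$, and write $X=\Ad(g)\epsilon(a)$ with $g\in G(\bar F)$. The cocycle $(\zeta,\sigma)\mapsto g^{-1}\theta(\zeta)\sigma(g)\theta_0(\zeta)^{-1}$ defines a class $\inv(\theta,X)\in\wt\SH(a)$. For $\eta\in\wt\SH(a)$ set
\begin{equation}\label{eq:Ja}
\RJ_a(\eta)=\sum_{\theta\in\Theta}\ \sum_{X}\RJ(\theta,X),
\end{equation}
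where $X$ runs over the $G^\theta(F)$-orbits in $\Fg_d(F)$ with $\chi(X)=a$ and $\inv(\theta,X)=\eta$. For each $\theta$ there is at most one such orbit.

Let $K=F((t))$ and $s^M=t$. Twisting $T_a$ by the $\mu_M$-torsor $s^M=t$ gives a torus over $K$, still denoted $T_a$. Put $\SH(a)=H^1(K,T_a)$. This is a finite group killed by $N$, and the inflation map $\wt\SH(a)\to\SH(a)$ is surjective (Lemma \ref{lem:local}). The tori $T_a$ and $\check T_a$ are dual. The cup product
\[
H^1(K,T_a[N])\times H^2(K,\check T_a[N])\longrightarrow H^3(K,\mu_N^{\otimes2})=\BZ/N\subset\BC^\times
\]
induces a perfect pairing $\langle\cdot,\cdot\rangle$ between $\SH(a)$ and $\check\SH(a)$. For a function $f$ on $\SH(a)$ write $\wh f(\check\xi)=\sum_\xi\langle\xi,\check\xi\rangle f(\xi)$. Finally set
\[
c(a)=\frac{|H^1(F,\check S_a^0)|\cdot[\check S_a(F):\check S_a^0(F)]}{|\ker(H^1(F,S_a)\to\SH(a))|}.
\]
The denominator is $1$ when $a$ is elliptic.

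\begin{thm}[Duality of orbital integrals]\label{thm:main}
For every $a\in\Fc_r^\rs(F)$, the functions $\RJ_a$ and $\check\RJ_a$ factor through $\SH(a)$ and $\check\SH(a)$, and
\[
\wh{\RJ_a}=c(a)\,\check\RJ_a.
\]
\end{thm}

Summing over a stable class gives the endoscopic form of the theorem.

\begin{cor}[Fundamental lemma for graded Lie algebras]\label{cor:main}
For $a\in\Fc_r^\rs(F)$, $\xi\in\SH(a)$ and $\check\xi\in\check\SH(a)$,
\[
\sum_{\eta\in H^1(F,S_a)}\langle\eta,\check\xi\rangle\,\RJ_a(\xi+\eta)
=[\check S_a(F):\check S_a^0(F)]\sum_{\check\eta\in H^1(F,\check S_a^0)}\langle\xi,\check\xi+\check\eta\rangle^{-1}\,\check\RJ_a(\check\xi+\check\eta).
\]
\end{cor}

If $\xi=\inv(\theta,X)$, the left side is the $\kappa$-orbital integral of $X$ for $\kappa=\langle\cdot,\check\xi\rangle$, summed over the unramified pure inner forms of $(G^\theta,\Fg_d)$. For elliptic $a$, every character $\kappa$ of $H^1(F,S_a)$ occurs. If $\xi=0$ and the stabilizers are connected, the right side is a stable orbital integral on a space $\check\Fg_d$. That space lies in the $\BZ/m$-graded pseudo-Levi subalgebra of $\check\Fg$ fixed by $\check\theta(\mu_N)$, and it plays the role of the endoscopic space. Here are the main cases.

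\begin{itemize}
\item Let $m=1$ and $r=0$. The corollary equates the $\kappa$-orbital integral on $\Fg$ with the stable orbital integral on the Lie algebra of $\check H$, where $H$ is the endoscopic group attached to $\kappa$. For $\kappa=1$ this is the non-standard fundamental lemma for dual groups, and the two statements together give the lemma of Langlands and Shelstad for Lie algebras. These are theorems of Ng\^o, and we claim no novelty for them.

\item Let $m=2$ and $r=1/2$. We obtain a fundamental lemma for the tangent space of every unramified quasi-split symmetric space of an adjoint group, classical or exceptional. For $G=\mathrm U_{2n}$ and elliptic $a$, each space $\check\Fg_d$ that occurs is the product of a space of the type studied in \cite{HL} and one of the type studied in \cite{Les25}. These products are the endoscopic spaces found in \cite{HL}. We have not compared our normalization with the transfer factors of those papers.

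\item Suppose that $S_a$ is finite. Then $\SH(a)=H^1(F,S_a)$ and $c(a)=|\check S_a(F)|$. The theorem has the form of the local reflection theorems that E. O'Dorney proved for certain spaces of forms (\cite{OD}). For $G=E_8$ and $m=2,3,5$, it says that $\RJ_a$ is an eigenfunction of the finite Fourier transform for the half-spin representation of $\mathrm{Spin}_{16}$, for $\wedge^3F^9$, and for $F^5\otimes\wedge^2F^5$.
\end{itemize}

The smallest graded case can be checked by hand. Take $G=\mathrm{SL}_2$, $m=2$, $r=1/2$ and $a$ integral, so that $\SH(a)=F^\times/F^{\times2}$ and $c(a)=2$. Up to a common factor, $\RJ_a(\xi)$ is the number of integers $j\in[0,\val a]$ with $j\equiv\val\xi\bmod2$. The function $\check\RJ_a$ equals $\val a+1$ at the trivial class. At the other unit class it equals $1$ or $0$ according as $\val a$ is even or odd, and it vanishes at the remaining two classes.

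We do not treat small $p$ or the symmetric spaces themselves, and we do not prove smooth transfer for graded Lie algebras.

The proof of Theorem \ref{thm:main} has three steps.
\begin{itemize}
\item We consider Higgs bundles on an orbifold projective line over $F$, whose fibers at $0$ are pairs $(\theta,X)$. Arithmetic duality shows that the analogue of the theorem holds for the volumes of each generic Hitchin fiber.
\item We impose an elliptic condition at $\infty$. It makes the Higgs bundles extend uniquely over $\CO$, so that $X$ is integral.
\item We let the order of the pole at $\infty$ tend to infinity. Then $X$ equidistributes in $\Fg_d(\CO)$, and the averages of the volumes converge to the orbital integrals.
\end{itemize}
The idea of integrating the $p$-adic volumes of dual Hitchin fibers is due to Groechenig, Wyss and Ziegler (\cite{GWZ}), who use it to count points over a finite field. The duality of the fibers goes back to \cite{DP} and \cite{CZ}; we prove the version we need directly. Hitchin systems on orbifold lines are related to gradings in \cite{OY}, and the limit in the third step resembles the one in \cite{HLN}.

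\subsubsection{Organization}

Section \ref{sec:tori} collects the duality statements for tori, and deduces Corollary \ref{cor:main} from Theorem \ref{thm:main}. Section \ref{sec:hitchin} proves the identity for a single Hitchin fiber. Section \ref{sec:proof} carries out the last two steps and determines the constants.

\section{Duality for tori}\label{sec:tori}

This section concerns dual tori over $F((t))$ and over $F(t)$. The arithmetic inputs are Tate's local duality and Euler characteristic formula (\cite[I.2]{Mil}). In particular, we use that $\prod_i|H^i(F,A)|^{(-1)^i}=1$ for a finite Galois module $A$ of order prime to $p$.

\subsection{Regular centralizers}\label{subsec:centralizers}

We require the following of $p$, for both $G$ and $\check G$.
\begin{enumerate}
\item[(P1)] $p>|\Phi|$, and $p$ divides neither $M$ nor $\det\iota$. The form on $\Ft=\check\Ft$ extends to perfect invariant forms on $\Fg$ and $\check\Fg$.

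\item[(P2)] The theory of regular centralizers (\cite{DG}, \cite[\S\S1--2]{Ngo}) holds over $\CO$. Thus $\Fc$ is an affine space, with homogeneous coordinates in which $\mu_m$ acts linearly. The map $[\Fg^{\mathrm{reg}}/G]\to\Fc$ is a gerbe banded by the regular centralizer and neutralized by $\epsilon$. Over the regular semisimple locus, the regular centralizer is the twist of $\BT$ by the $W$-torsor $\Ft\to\Fc$. At a regular element $X$ the sequence
\begin{equation}\label{eq:kostant}
0\longrightarrow T^*_{\chi(X)}\Fc\xrightarrow{\ (d\chi)^t\ }\Fg\xrightarrow{\ \ad X\ }\Fg\xrightarrow{\ d\chi\ }T_{\chi(X)}\Fc\longrightarrow0
\end{equation}
is exact.

\item[(P3)] For every grading, and for $i\in\{0,d\}$, if $\Fg_i(F)$ contains a regular semisimple element, then so does $\Fg_i(k)$.
\end{enumerate}
Conditions (P1) and (P2) hold for large $p$. As for (P3), over the strict henselization of $\CO$ every grading is conjugate to one with values in $\BT\rtimes\mu_M$ (\cite[\S7]{Ste}). Up to conjugacy these form a finite list, defined over the ring of integers of a fixed number field localized at $M$. So for large $p$ the discriminant vanishes identically on $\Fg_i$ over $k$ only if it does over $F$. It has degree $|\Phi|<q$, and (P3) follows.

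By (P2), the tori $T_a$ and $\check T_a$ are twists of $\BT$ and $\check\BT$ by the same $\Pi$-equivariant $W$-torsor. They are therefore dual, $\iota$ defines an isogeny between them, and $\Pi$ acts on $\Lambda_a$ through a subgroup of $\Omega$.

\subsection{N\'eron models}\label{subsec:neron}

Let $C=\BP^1_F$, with coordinate $t$. Let $Y$ be $C$, $\BG_m\subset C$, or $\Spec F[[t]]$. Let $j:U\to Y$ be a dense open subset, let $T$ be a torus over $U$ with cocharacter lattice $\Lambda$ and monodromy in $\Omega$, and let $\check T$ be the dual torus. The residue fields have characteristic zero. So $R^1j_*T=0$, and the N\'eron model $j_*T$ has component group $\Lambda_{I_x}$ at a geometric point $x$, where $I_x$ is the inertia group.

\begin{defin}
A \emph{model} of $T$ is an open subgroup $\CJ\subset j_*T$ whose component group at each $x$ is either $0$ or $(\Lambda_{I_x})_\tors$. Models of $T$ and $\check T$ are \emph{dual} if, at each $x$, one is of the first kind and the other of the second.
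\end{defin}

The groups $(\Lambda_{I_x})_\tors$ and $(\check\Lambda_{I_x})_\tors$ have the same order, so there is no condition where they vanish.

Fix a prime $\ell\neq p$, and let $\BL=T_\ell T$. Let $\CF$ be the $\ell$-adic complex defined by the complexes $[\CJ\xrightarrow{\ell^i}\CJ]$ in degrees $0$ and $1$. There are exact sequences
\begin{equation}\label{eq:kummer}
0\longrightarrow H^{i-1}(Y,\CJ)^\wedge_\ell\longrightarrow H^i(Y,\CF)\longrightarrow T_\ell H^i(Y,\CJ)\longrightarrow0,
\end{equation}
whose last term is torsion free. The same construction applied to $j_*T$ gives $Rj_*\BL$. So $\CF$ is the truncation of $Rj_*\BL$ that keeps $j_*\BL$ and, at each $x$, either nothing or the torsion of $(R^1j_*\BL)_x=\Lambda_{I_x}\otimes\BZ_\ell$.

\begin{lem}\label{lem:verdier}
If $\CJ$ and $\check\CJ$ are dual, then $\check\CF\simeq R\mathcal{H}om(\CF,\BZ_\ell(2))$.
\end{lem}

\begin{proof}
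Let $\CG$ be the right side; it agrees with $\check\BL$ on $U$. By biduality we may assume that $\CF=j_*\BL$ near $x$. The stalk of $\CF$ at $x$ is then free in degree $0$, and its costalk is $\Lambda_{I_x}\otimes\BZ_\ell$ in degree $2$. Dually, the costalk of $\CG$ is free in degree $2$, and its stalk lies in degrees $0$ and $1$, with torsion $H^1$. Hence $\CG\to Rj_*\check\BL$ is an isomorphism on $\mathcal H^0$, and it identifies $\mathcal H^1(\CG)_x$ with the torsion subgroup of $(R^1j_*\check\BL)_x$.
\end{proof}

Write $P^*=R\Hom(P,\BZ_\ell)$. Poincar\'e duality and Tate duality give
\begin{equation}\label{eq:duality}
R\Gamma(C,\check\CF)\simeq R\Gamma(C,\CF)^*[-4],\qquad
R\Gamma(K,\check\BL)\simeq R\Gamma(K,\BL)^*[-3].
\end{equation}
The group $H^1(K,T)$ is killed by $|\Omega|$, so it is a quotient of the finite group $H^1(K,T[N])$. By \eqref{eq:kummer} its $\ell$-part is $H^2(K,\BL)_\tors$. The second isomorphism in \eqref{eq:duality} pairs this group perfectly with $H^2(K,\check\BL)_\tors$. This is the pairing $\langle\cdot,\cdot\rangle$ of the introduction (see also \cite{HS}), up to a sign that plays no role because all our functions are real.

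Let $\partial Y=\Spec K$ if $Y=\Spec F[[t]]$, and $\partial Y=\Spec F((t))\sqcup\Spec F((t^{-1}))$ if $Y=\BG_m$.

\begin{lem}\label{lem:annihilator}
Let $Y$ be one of these two schemes, and let $\CJ,\check\CJ$ be dual models. Suppose that for every $\ell\neq p$ the groups $H^1(Y,\CJ)^\wedge_\ell$ and $H^1(Y,\check\CJ)^\wedge_\ell$ are finite, and that $H^2(Y,\check\CF)\to H^2(\partial Y,\check\BL)$ has finite kernel. Then the images of $H^1(Y,\CJ)$ in $H^1(\partial Y,T)$ and of $H^1(Y,\check\CJ)$ in $H^1(\partial Y,\check T)$ are exact annihilators of each other.
\end{lem}

\begin{proof}
Let $P=R\Gamma(Y,\CF)$. The localization triangle and Lemma \ref{lem:verdier} give a distinguished triangle
\[
R\Gamma(Y,\check\CF)\longrightarrow R\Gamma(\partial Y,\check\BL)\longrightarrow P^*[-3],
\]
whose second arrow is dual to restriction. The torsion subgroup of $H^2(P^*[-3])$ is the Pontryagin dual of $H^2(P)_\tors$, which is $H^1(Y,\CJ)^\wedge_\ell$ by \eqref{eq:kummer}. So a torsion class in $H^2(\partial Y,\check\BL)$ annihilates the image of $H^1(Y,\CJ)$ if and only if it comes from $H^2(Y,\check\CF)$. By hypothesis any preimage is torsion, and so lies in $H^1(Y,\check\CJ)^\wedge_\ell$.
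\end{proof}

\subsection{The groups \texorpdfstring{$\SH(a)$}{H(a)}}

Let $a\in\Fc_r^\rs(F)$. Consider the natural maps
\[
\beta:H^1(F,S_a)\longrightarrow\SH(a),\qquad \check\beta:H^1(F,\check S_a^0)\longrightarrow\check\SH(a).
\]

\begin{lem}\label{lem:local}
\begin{enumerate}
\item The map $\wt\SH(a)\to\SH(a)$ is surjective with finite kernel. It is bijective if $a$ is elliptic.
\item The images of $\beta$ and $\check\beta$ are exact annihilators of each other.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $R$ be the union of the rings $F'[[s]]$ for $F'/F$ finite. The field $R[s^{-1}]$ is Galois over $K$ with group $\Pi$ and splits $T_a$. So $\SH(a)=H^1(\Pi,T_a(R[s^{-1}]))$ by Hilbert 90. Also $\wt\SH(a)=H^1(\Pi,T_a(R))$, because the kernel of reduction modulo $s$ is uniquely divisible. The $s$-adic valuation gives an exact sequence
\[
\Lambda_a^\Pi\longrightarrow\wt\SH(a)\longrightarrow\SH(a)\longrightarrow H^1(\Pi,\Lambda_a).
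\]
The first arrow kills $M\Lambda_a^\Pi$. The subgroup $\mu_N\subset\mu_M$ acts trivially on $T_a$, so every class in $\SH(a)$ has a cocycle with values in the subfield $\bigcup F'((s^N))$. Its image under the last arrow is therefore divisible by $N$. But $H^1(\Pi,\Lambda_a)$ is killed by $|\Omega|$, so the last arrow is zero.

(2) Apply Lemma \ref{lem:annihilator} over $F[[t]]$, with $\CJ$ of the second kind and $\check\CJ$ of the first. Their special fibers are extensions of $S_a$ and $\check S_a^0$ by unipotent groups. So $H^1(Y,\CJ)=H^1(F,S_a)$ and $H^1(Y,\check\CJ)=H^1(F,\check S_a^0)$, and these are finite. For $V=\check\BL\otimes\BQ$, the map $H^2(F,V^I)\to H^2(K,V)$ is injective, because $V^I$ is a direct summand of $V$ and $\Gal(\bar K/K)\to\Gamma$ has a section.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}, given Theorem \ref{thm:main}]
By Fourier inversion,
\[
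\RJ_a(\xi+\eta)=\frac{c(a)}{|\SH(a)|}\sum_{\check\xi'\in\check\SH(a)}\langle\xi+\eta,\check\xi'\rangle^{-1}\check\RJ_a(\check\xi').
\]
Multiply by $\langle\eta,\check\xi\rangle$ and sum over $\eta$. By Lemma \ref{lem:local}(2), only the classes $\check\xi'\in\check\xi+\im\check\beta$ survive. We obtain the right side of the corollary with the constant
\[
\frac{c(a)\,|H^1(F,S_a)|}{|\SH(a)|\,|\ker\check\beta|}=\frac{c(a)\,|\ker\beta|}{|H^1(F,\check S_a^0)|}=[\check S_a(F):\check S_a^0(F)],
\]
where we used $|\SH(a)|=|\im\beta|\,|\im\check\beta|$.
\end{proof}

\subsection{Regular reduction}

Suppose that $a\in\Fc_r(\CO)$ has regular semisimple reduction. Then $T_a$ extends to a torus over $\CO$. Put $\Pi_k=\mu_M(\bar k)\rtimes\Gal(\bar k/k)$. By Hilbert 90, $\wt\SH(a)=H^1(\Pi_k,T_a(F^\ur))$. A uniformizer $\varpi$ of $F$ gives $T_a(F^\ur)=T_a(\CO^\ur)\times\Lambda_a$. Hence
\begin{equation}\label{eq:residue}
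\wt\SH(a)=\wt\SH^\ur(a)\oplus H^1(\Pi_k,\Lambda_a),\qquad\text{where }\wt\SH^\ur(a)=H^1(\Pi_k,T_a(\CO^\ur)).
\end{equation}
We call the projection to the second summand the \emph{residue}.

\begin{lem}\label{lem:good}
\begin{enumerate}
\item $\wt\SH^\ur(a)$ is the preimage of a subgroup $\SH^\ur(a)\subset\SH(a)$, whose annihilator is $\check\SH^\ur(a)$.
\item The map $\inv$ is a bijection from the pairs $(\theta,X)$, with $\theta\in\Theta$, $X\in\Fg_d(\CO)$ taken modulo $G^\theta(\CO)$ and $\chi(X)=a$, onto $\wt\SH^\ur(a)$. For each such pair, $\RJ(\theta,X)=\vol(S_a(\CO))^{-1}$.
\item $|\SH^\ur(a)|\vol(S_a(\CO))^{-1}=c(a)\vol(\check S_a(\CO))^{-1}$.
\end{enumerate}
Consequently Theorem \ref{thm:main} holds for $a$.
\end{lem}

\begin{proof}
(1) The field $F^\ur K(s)$ has Galois group $\Pi_k$ over $K$. Its multiplicative group is the product of $\varpi^\BZ$, of $\bar k^\times s^\BZ$, and of a group that is uniquely divisible by every prime $\ell\neq p$. Hence
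\[
\SH(a)=H^1(k((t)),T_a)\oplus H^1(\Pi_k,\Lambda_a),
\]
compatibly with \eqref{eq:residue}. Let $\SH^\ur(a)$ be the first summand. Its classes, and those of $\check\SH^\ur(a)$, are defined over $\CO[[t]][t^{-1}]$. By purity this ring has $H^3(\,\cdot\,,\mu_N^{\otimes2})=0$, so the two subgroups are orthogonal. Since $\Lambda_a=X^*(\check T_a)$, Tate--Nakayama duality over $k((t))$ shows that the second summand has the order of $\check\SH^\ur(a)$. This proves (1).

(2) Such an $X$ has regular reduction, and $G$-torsors over $\CO$ are trivial. By (P2) the pairs are classified by the $\mu_M$-equivariant $T_a$-torsors over $\CO$, that is, by $\wt\SH^\ur(a)$. In particular a $G^\theta(F)$-orbit meets $\Fg_d(\CO)$ in at most one $G^\theta(\CO)$-orbit, and $\RD=1$ there. The formula for $\RJ(\theta,X)$ follows.

(3) Let $B$ be the group of coinvariants of $\mu_M$ in $\Lambda_a$, which is the component group of the N\'eron model. Then $B_\tors=\pi_0(S_a)$ and $B/B_\tors=X^*(\check S_a^0)$. By Lang's theorem $\SH^\ur(a)=H^1(k,B)$, so there is an exact sequence
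\[
H^0(k,B/B_\tors)\longrightarrow H^1(k,\pi_0(S_a))\longrightarrow\SH^\ur(a)\longrightarrow H^1(k,X^*(\check S_a^0))\longrightarrow0.
\]
The second term is $H^1(\CO,S_a)$. It has order $|\pi_0(S_a)(k)|$ and injects into $H^1(F,S_a)$. The kernel of $\beta$ is the image of $H^0(F,B/B_\tors)$ under the connecting map of the N\'eron model. This connecting map is defined over $\CO$, so $\ker\beta$ is the image of the first arrow. The last term has the order of $H^1(F,\check S_a^0)$. Thus
\[
|\SH^\ur(a)|=|\pi_0(S_a)(k)|\cdot|H^1(F,\check S_a^0)|\,/\,|\ker\beta|.
\]
By Lang's theorem, $\vol S_a(\CO)=|\pi_0(S_a)(k)|\vol S_a^0(\CO)$, likewise for $\check S_a$, and $[\check S_a(F):\check S_a^0(F)]=|\pi_0(\check S_a)(k)|$. The isogenous tori $S_a^0$ and $\check S_a^0$ have the same number of points over $k$. This gives (3).
\end{proof}

\subsection{Volumes}

We return to the setting of Subsection \ref{subsec:neron} with $Y=C$, and assume that $T$ is anisotropic over $F(t)$. The stack of $\CJ$-torsors on $C$ is smooth. So for $i=0,1$ the group $H^i(C,\CJ)$ is a commutative $p$-adic Lie group with Lie algebra $H^i(C,\Lie\CJ)$.

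These groups are compact. Indeed, let $\wt C\to C$ be the Galois cover that splits $T$, with group $\Delta$. By restriction and norm, multiplication by $|\Delta|$ on $H^i(C,\CJ)$ factors through $(\Lambda\otimes H^i(\wt C,\BG_m))^\Delta$. This last group is compact because $\Lambda^\Delta=0$: for $i=0$ it consists of the points of a group of multiplicative type with anisotropic identity component, and for $i=1$ it is closed in $\Lambda\otimes\mathrm{Pic}^0(\wt C)$. On the other hand, multiplication by $|\Delta|$ is open and has finite kernel.

The isogeny $\iota$ identifies $\Lie\CJ$ with $\Lie\check\CJ$. Fix Haar measures on $H^0$ and $H^1$ of this vector bundle, use them for both groups, and set
\[
v(\CJ)=\vol H^1(C,\CJ)\,/\,\vol H^0(C,\CJ).
\]

\begin{pro}\label{pro:volume}
If $\CJ$ and $\check\CJ$ are dual, then $v(\CJ)=v(\check\CJ)$.
\end{pro}

\begin{proof}
Each of the four groups is the product of a pro-$p$ group and a finite group of order prime to $p$. Let $\CJ^0$ denote the identity component. The maps $\CJ\leftarrow\CJ^0\to\check\CJ^0\to\check\CJ$ have kernels and cokernels killed by an integer prime to $p$. So they induce volume preserving isomorphisms on the pro-$p$ parts. It remains to show, for $\ell\neq p$, that the ratio
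\[
v_\ell(\CJ)=|H^1(C,\CJ)_\ell|\,/\,|H^0(C,\CJ)_\ell|
\]
of the orders of the $\ell$-parts is the same for $\CJ$ and $\check\CJ$.

By \eqref{eq:kummer}, $H^0(C,\CF)=0$ and $H^1(C,\CF)=H^0(C,\CJ)_\ell$, and the same holds for $\check\CF$. By \eqref{eq:duality}, $H^3(C,\CF)$ and $H^4(C,\CF)$ are finite. Tate's formula shows that the alternating sum of the ranks is zero, so $H^2(C,\CF)$ is finite too. It then equals $H^1(C,\CJ)_\ell$. Now \eqref{eq:duality} says that $H^i(C,\CF)$ is Pontryagin dual to $H^{5-i}(C,\check\CF)$. Therefore
\[
\eu(\CF):=\prod_i|H^i(C,\CF)|^{(-1)^i}=\frac{v_\ell(\CJ)}{v_\ell(\check\CJ)}=\eu(\check\CF)^{-1}.
\]
The cones of the maps $\CF\leftarrow j_*\BL\xrightarrow{\iota}j_*\check\BL\to\check\CF$ have finite cohomology over $C_{\bar F}$. By Tate's formula again, $\eu(\CF)=\eu(\check\CF)$. Hence $\eu(\CF)=1$.
\end{proof}

\section{Duality for Hitchin fibers}\label{sec:hitchin}

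In this section we prove the analogue of Theorem \ref{thm:main} in which orbital integrals are replaced by volumes of a generic Hitchin fiber over $F$.

\subsection{Higgs bundles}

Let $\BP^1$ be the projective line over $\CO$ with coordinate $s$, and let $\zeta\in\mu_M$ act on functions by $s\mapsto\zeta s$. Put $\CC=[\BP^1/\mu_M]$. The coarse space of $\CC_F$ is the line $C$ with coordinate $t=s^M$. For a large integer $n$, let $L$ be the equivariant line bundle attached to the divisor $d\cdot0+nM\cdot\infty$. It has degree $\deg L=d+nM>0$.

Let $\Bun$ be the smooth $\CO$-stack of $G$-torsors $E$ on $\BP^1$ with an action of $\mu_M$ compatible with its actions on $\BP^1$ and on $G$. Let $\CM$ be the stack of pairs $(E,\phi)$, where $\phi$ is an invariant section of $\ad E\otimes L$. Twisting $\Fc$ by $L$ gives a vector bundle $\Fc_L$ on $\CC$. The Hitchin base $\CA=H^0(\CC,\Fc_L)$ is the same for $G$ and $\check G$, and so is the vector bundle $\Fj=\Fc_L^\vee\otimes L$. We write $\CM_b$ for the fiber of $\chi:\CM\to\CA$ over $b$.

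We trivialize $L$ by $s^{-d}$ at $0$ and by $s^{nM}$ at $\infty$. Then $\phi(0)$ has degree $d$ and $\phi(\infty)$ has degree $0$ for the actions of $\mu_M$ on the fibers of $E$. For $b\in\CA$ we write
\[
a=b(0)\in\Fc_r,\qquad a'=b(\infty)\in\Fc_0.
\]
All earlier notation applies to $a'$, with $r=0$ and with the field $F((t^{-1}))$.

The trivial torsor on $\BG_m$ with the Higgs field $\epsilon(b)$ extends over $0$ and $\infty$ by the gauge transformations $\rho^\vee(s^{-d})$ and $\rho^\vee(s^{nM})$. This gives a section of $\CM\to\CA$. Its fiber at $0$ is $(\theta_0,\epsilon(a))$, and its fiber at $\infty$ is $\epsilon(a')$ with the pinned action of $\mu_M$.

Let $\CA^\diamondsuit\subset\CA_F$ be the open set where the discriminant of $b$ has only simple zeros on $\BP^1$, none of them at $0$ or $\infty$. Let $b\in\CA^\diamondsuit(F)$, and let $\CJ_b$ be the pullback of the regular centralizer to $\CC_F$. Every Higgs field over $b$ is everywhere regular (\cite[\S4.7]{Ngo}). So the section above identifies $\CM_b(F)$ with the groupoid of $\CJ_b$-torsors on $\CC_F$. Restricting a torsor $x$ to the two orbifold points gives classes
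\[
x_0\in\wt\SH(a),\qquad x_\infty\in\wt\SH(a').
\]
If the fiber of $x$ at $0$ is a pair $(\theta,X)$, then $x_0=\inv(\theta,X)$. By \eqref{eq:kostant}, $\Lie\CJ_b=\Fj_F$, compatibly with $\iota$.

\begin{lem}\label{lem:models}
The direct image $\CJ$ of $\CJ_b$ on $C$ is a model, of the second kind at $0$ and $\infty$. At all other points $\CJ$ and $\check\CJ$ are dual.
\end{lem}

\begin{proof}
Near $0$ and $\infty$, the group $\CJ$ consists of the $\mu_M$-invariants in the Weil restriction of a torus. This is the model of the second kind. At a zero of the discriminant, inertia acts by the reflection in a root $\alpha$. By the description of the regular centralizer in \cite{DG} and \cite[\S2.4]{Ngo}, $\CJ$ is there the open subgroup of the N\'eron model with component group $\pi_0(\ker\alpha)$. This group is nontrivial exactly when $\alpha$ is divisible by $2$ in $\check\Lambda$. Similarly $\check\CJ$ is disconnected exactly when $\alpha^\vee$ is divisible by $2$ in $\Lambda$. The two cases exclude each other. The group
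\[
(\Lambda_{I_x})_\tors=(\BQ\alpha^\vee\cap\Lambda)/\alpha(\Lambda)\alpha^\vee
\]
has order $2$ in either case, and is trivial otherwise.
\end{proof}

\subsection{The identity on a fiber}

Let $b\in\CA^\diamondsuit(F)$ with $a'$ elliptic. Then the generic fiber of $\CJ$ is anisotropic. We have $H^0(\CC_F,\CJ_b)=H^0(C,\CJ)$, and $H^1(\CC_F,\CJ_b)$ contains $H^1(C,\CJ)$ with finite index. We normalize the Haar measures on these compact groups by giving the lattices $H^i(\CC,\Fj)$ volume one. Set
\[
\RV_b(\eta,\eta')=\frac{\vol\{x\in H^1(\CC_F,\CJ_b)\mid x_0=\eta,\ x_\infty=\eta'\}}{\vol H^0(\CC_F,\CJ_b)}.
\]

\begin{pro}\label{pro:fiber}
The function $\RV_b$ factors through $\SH=\SH(a)\times\SH(a')$, and
\[
\wh{\RV_b}=c(a)c(a')\,\check\RV_b.
\]
\end{pro}

\begin{proof}
Let $\Sigma\subset\SH$ be the image of $H^1(\BG_m,\CJ)$. A torsor on $\CC_F$ is obtained by gluing a torsor on $\BG_m$ to torsors on the formal neighborhoods of the orbifold points, and the latter are classified by $\wt\SH(a)$ and $\wt\SH(a')$. So the image of the homomorphism $x\mapsto(x_0,x_\infty)$ is the full preimage of $\Sigma$. Hence
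\[
\RV_b=w\cdot\mathbf 1_\Sigma,\qquad\check\RV_b=\check w\cdot\mathbf 1_{\check\Sigma},
\]
where $w=\RV_b(0,0)$ and $\check w=\check\RV_b(0,0)$.

We claim that $\check\Sigma=\Sigma^\perp$. By Lemma \ref{lem:local}(1), every torsor on $\BG_m$ extends to $\CC_F$, so the $\ell$-adic completions in Lemma \ref{lem:annihilator} are finite. The kernel in that lemma is the image of $H^2_c(\BG_m,\check\CF)$. This image is finite, because the map from $H^2_c$ factors through the group $H^2(C,\check\CF)$, which is finite by the proof of Proposition \ref{pro:volume}. The claim follows. It remains to prove that
\begin{equation}\label{eq:mass}
w\,|\Sigma|=c(a)c(a')\,\check w.
\end{equation}

Put $S=S_a\times S_{a'}$. Let $\beta:H^1(F,S)\to\SH$ and $\check\beta:H^1(F,\check S^0)\to\check\SH$ be the natural maps. By gluing, $H^1(C,\CJ)\to H^1(F,S)$ has image $\beta^{-1}(\Sigma)$. Its kernel consists of the $x$ with $x_0=x_\infty=0$. Thus
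\begin{equation}\label{eq:v1}
v(\CJ)=w\,|\ker\beta|\,|\Sigma\cap\im\beta|.
\end{equation}

Let $\check\CJ'\subset\check\CJ$ be the model that is connected at $0$ and $\infty$ and agrees with $\check\CJ$ elsewhere. By Lemma \ref{lem:models} it is dual to $\CJ$. The map $H^1(C,\check\CJ')\to H^1(F,\check S^0)$ has image $\check\beta^{-1}(\check\Sigma)$. Let $Z'$ be its kernel, and let $Z$ be the kernel of $H^1(C,\check\CJ)\to H^1(F,\check S)$. The quotient $\check\CJ/\check\CJ'$ is $\pi_0(\check S)$, supported at the two points. This gives an exact sequence
\[
0\to H^0(C,\check\CJ')\to H^0(C,\check\CJ)\to\check S(F)/\check S^0(F)\to Z'\to Z\to0.
\]
Therefore
\begin{equation}\label{eq:v2}
v(\check\CJ')=[\check S(F):\check S^0(F)]\,\check w\,|\ker\check\beta|\,|\check\Sigma\cap\im\check\beta|.
\end{equation}
By the claim and Lemma \ref{lem:local}(2), $\check\Sigma\cap\im\check\beta$ is the annihilator of $\Sigma+\im\beta$. So its order is
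\[
\frac{|\SH|\,|\Sigma\cap\im\beta|}{|\Sigma|\,|\im\beta|}=\frac{|\im\check\beta|\,|\Sigma\cap\im\beta|}{|\Sigma|}.
\]
By Proposition \ref{pro:volume}, the quantities \eqref{eq:v1} and \eqref{eq:v2} are equal. This is \eqref{eq:mass}.
\end{proof}

\section{Proof of the duality theorem}\label{sec:proof}

In this section we average Proposition \ref{pro:fiber} over the integral points of the Hitchin base and let $n$ tend to infinity. Both sides of Theorem \ref{thm:main} vanish unless $a$ is integral, so we consider only integral $a$.

\subsection{Integral points}

The identity component of the fixed group of $\vartheta$ in $G_k$ is reductive. Its connected center is anisotropic, by our assumption on $G$, so it has an anisotropic maximal torus. By (P3) the Lie algebra of this torus contains an element that is regular semisimple in $\Fg$ over $\bar k$, hence one over $k$, as $q>|\Phi|$. Let $\bar a'\in\Fc_0(k)$ be the image of such an element. Every lift $a'\in\Fc_0(\CO)$ is elliptic and has regular reduction, and $T_{a'}$ with its $\mu_M$-action does not depend on the lift.

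Let $\CA^*$ be the set of $b\in\CA(\CO)\cap\CA^\diamondsuit(F)$ such that $b(\infty)$ reduces to $\bar a'$. For $b\in\CA^*$ set
\[
\RV_b^\ur(\eta)=\sum_{\eta'\in\SH^\ur(a')}\RV_b(\eta,\eta').
\]
By Proposition \ref{pro:fiber} and Lemma \ref{lem:good}(1), this function factors through $\SH(a)$, and
\begin{equation}\label{eq:fiber-ur}
\wh{\RV_b^\ur}=c_\infty\,c(a)\,\check\RV_b^\ur,\qquad c_\infty=c(a')/|\check\SH^\ur(a')|.
\end{equation}
The constant $c_\infty>0$ is independent of $b$ and $n$.

\begin{lem}\label{lem:extension}
For $b\in\CA^*$, the functor $\CM_b(\CO)\to\CM_b(F)$ is fully faithful. Its essential image consists of the torsors $x$ with $x_\infty\in\SH^\ur(a')$.
\end{lem}

\begin{proof}
Let $U\subset\CC$ be the open substack where $b$ is regular semisimple. It contains the orbifold point $\infty$ over $\CO$. On $U$, Higgs bundles with invariant $b$ are torsors under a torus $T$, whose cocharacter sheaf we denote by $\Lambda_b$. Since $U$ is smooth over $\CO$, the valuation along the special fiber gives an exact sequence
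\begin{multline*}
0\to H^0(U,T)\to H^0(U_F,T)\to H^0(U_k,\Lambda_b)\\
\to H^1(U,T)\to H^1(U_F,T)\xrightarrow{\ \partial\ }H^1(U_k,\Lambda_b).
\end{multline*}
The restriction of $\partial x$ to $\infty$ is the residue of $x_\infty$ in $H^1(\Pi_k,\Lambda_{a'})$.

Since $a'$ is elliptic, both $H^0(U_k,\Lambda_b)$ and $H^0(\Pi_k,\Lambda_{a'})$ vanish. Consequently
\[
H^1(U_k,\Lambda_b)=H^0(U_k,\Lambda_b\otimes\BQ/\BZ),\qquad H^1(\Pi_k,\Lambda_{a'})=H^0(\Pi_k,\Lambda_{a'}\otimes\BQ/\BZ).
\]
As $U_k$ is connected, restriction from the first group to the second is injective. So $x|_{U_F}$ extends to $U$ if and only if $x_\infty\in\SH^\ur(a')$. The extension is then unique, and all automorphisms extend.

Gluing it to $x$ gives an equivariant Higgs bundle on the complement of finitely many closed points in the regular surface $\BP^1_\CO$. A torsor under a reductive group extends across such a set (\cite[Th\'eor\`eme 6.13]{CTS}). By normality, so do the action of $\mu_M$, the Higgs field, and all isomorphisms.
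\end{proof}

Let $\CM^*$ be the set of isomorphism classes of $\CO$-points of $\CM$ that lie over $\CA^*$. The fiber at $0$ of such a point is a pair $(\theta,X)$, with $\theta\in\Theta$ and $X\in\Fg_d(\CO)$ determined up to $G^\theta(\CO)$.

\subsection{Comparison of measures}

The tangent complex of $\CM$ at $(E,\phi)$ is
\[
R\Gamma\big(\CC,[\ad E\xrightarrow{\ad\phi}\ad E\otimes L]\big),
\]
with the two terms in degrees $-1$ and $0$. The stack $\CM$ is smooth over $\CO$ wherever $\phi(\infty)$ is regular semisimple. Indeed, by Serre duality the obstruction space is dual to a space of sections of $\ad E\otimes L^{-1}\otimes\Omega^1_{\BP^1}$ that commute with $\phi$. Such a section is generically semisimple. Its invariants are sections of negative line bundles, so it is also nilpotent, and hence zero.

The smooth locus of $\CM$ is locally a quotient $[Z/\GL_h]$, with $Z$ smooth over $\CO$, and the same is true of $\Bun$. The isomorphism classes of $\CO$-points of such a quotient form the set $Z(\CO)/\GL_h(\CO)$. Let $\nu$ be the image of the canonical measure of $Z(\CO)$, divided by the canonical volume of $\GL_h(\CO)$. We use two properties of $\nu$.
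\begin{itemize}
\item By Weil's formula, the points reducing to a given $k$-point $\bar x$ have total mass $q^{-\dim}/|\Aut(\bar x)|$, where $\dim$ is the relative dimension of the stack at $\bar x$.
\item On $\CM^*$, by the change of variables formula, $\nu$ is the measure defined by the $\CO$-lattice in the determinant of the tangent complex, with each point weighted by the inverse volume of its automorphism group.
\end{itemize}

Let $\omega\subset\Fc_r(\CO)\cap\Fc_r^\rs(F)$ be a compact open set, so small that the equivariant $W$-torsor defining $T_a$ is constant on $\omega$. We use this to identify the groups $\wt\SH(a)$ for $a\in\omega$, and we fix $\eta$ in this group. Let $\Fg_d(\omega,\eta)$ be the compact set of $X\in\Fg_d(\CO)$ with $\chi(X)\in\omega$ and $\inv(\theta,X)=\eta$. Let $\CM^*(\omega,\eta)\subset\CM^*$ be defined by the same conditions on the fiber at $0$. Give $\CA(\CO)$ and $\Fc_r(\CO)$ volume one, and put
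\[
I_n(\omega,\eta)=\int_{b\in\CA^*,\ b(0)\in\omega}\RV_b^\ur(\eta)\ud b.
\]

\begin{lem}\label{lem:jacobian}
There are positive locally constant functions $\Jac_\theta$ on the regular semisimple part of $\Fg_d(\CO)$ and $u$ on $\Fc_r^\rs(F)$, and constants $v_\theta>0$, all independent of $n$, such that
\begin{align}
I_n(\omega,\eta)&=\int_{\CM^*(\omega,\eta)}\Jac_\theta(X)\ud\nu,\label{eq:jac1}\\
\int_{\Fg_d(\omega,\eta)}\Jac_\theta(X)\ud X&=v_\theta\int_\omega u(a)\sum_X\RJ(\theta,X)\ud a,\label{eq:jac2}
\end{align}
where the sum is the inner sum in \eqref{eq:Ja}. The function $u$ is the same for $G$ and $\check G$.
\end{lem}

\begin{proof}
For a complex $P$ of $\CO$-modules with cohomology of finite length, write $\len(P)=\sum_i(-1)^i\operatorname{length}H^i(P)$. Let $(E,\phi)\in\CM^*$. Consider the complex of equivariant vector bundles on $\BP^1_\CO$
\[
\CE=[\,\Fj\longrightarrow\ad E\xrightarrow{\ \ad\phi\ }\ad E\otimes L\longrightarrow\Fc_L\,],
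\]
placed in degrees $0$ to $3$, with the maps of \eqref{eq:kostant}. It is exact on the generic fiber and near $\infty$, so its cohomology sheaves have finite length. Put
\[
l_j=\len R\Gamma(\BP^1,s^j\CE)^{\mu_M},\qquad s^j\CE:=\CE(-j\cdot0).
\]

The complex $R\Gamma(\CC,\CE)[2]$ is the total complex of the sequence formed by $R\Gamma(\CC,\Fj)[1]$, the tangent complex of $\CM$, and the tangent space of $\CA$. The lattices in the two outer terms define the measure on the Hitchin fiber used for $\RV_b$ and the measure $\ud b$. The lattice in the middle term defines $\nu$. So the product of the first two measures is $q^{l_0}\nu$. By Lemma \ref{lem:extension}, \eqref{eq:jac1} holds with $q^{l_0}$ in place of $\Jac_\theta(X)$.

We now compute $l_0$. Multiplication by $s^j$ identifies $l_j$ with the alternating length of one $\mu_M$-isotypic part of $R\Gamma(\BP^1,\CE)$. So $l_j$ has period $M$, and $\sum_{j=0}^{M-1}l_j=\len R\Gamma(\BP^1,\CE)$. The invariant form gives $\CE\simeq R\mathcal{H}om(\CE,L)[-3]$. On a regular surface, the dual of a sheaf of finite length is a sheaf of the same length placed in degree $2$. So the total alternating length equals its own negative:
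\begin{equation}\label{eq:sumzero}
l_0+l_1+\dots+l_{M-1}=0.
\end{equation}

The fiber of $\CE$ at $0$ is the complex \eqref{eq:kostant} for $X$. It is the direct sum over $i\in\BZ/M$ of complexes of $\CO$-modules
\[
\CE_i=[\,\Fj_i\longrightarrow\Fg_i\xrightarrow{\ \ad X\ }\Fg_{i+d}\longrightarrow\Fj_i'\,],
\]
where $\Fj_i$ and $\Fj'_i$ are eigenspaces in the fibers of $\Fj$ and $\Fc_L$. Set $e_i(X)=q^{-\len\CE_i}$. The invariant part of $s^j\CE/s^{j+1}\CE$ is $\CE_{-j}$, so $q^{l_{j+1}}=q^{l_j}e_{-j}(X)$. By periodicity $\prod_ie_i(X)=1$. Then \eqref{eq:sumzero} gives
\[
q^{l_0}=\prod_{j=0}^{M-1}e_{-j}(X)^{j/M}=\prod_{i=1}^{M-1}e_i(X)^{1-i/M}.
\]
We take this for $\Jac_\theta(X)$, which proves \eqref{eq:jac1}.

The complex $\CE_0\otimes F$ is exact. So $\chi:\Fg_d\to\Fc_r$ is a submersion at $X$, and the orbit of $X$ is open in the fiber. The change of variables formula reads
\[
\ud X=e_0(X)\,\frac{\ud g}{\ud_\Fj x}\ud a,
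\]
where $\ud g$ and $\ud_\Fj x$ are the measures on $G^\theta(F)$ and $S_X(F)$ defined by the lattices $\Fg_0(\CO)$ and $\Fj_0$. Using $\prod_ie_i=1$ once more, we get
\[
e_0(X)\Jac_\theta(X)=\prod_{i=0}^{M-1}e_i(X)^{\frac12-\frac iM}.
\]
Finally, $\delta_i(X)/e_i(X)$ is the product of the moduli of the maps $\Fj_i\otimes F\to\Ft_i$ and $\Ft_{i+d}\to\Fj_i'\otimes F$. The modulus of the first map for $i=0$ also compares $\ud_\Fj x$ with the measure used in \eqref{eq:orbital}. These maps are determined by $a$, by the quotient map $\Ft\to\Fc$ and by the form on $\Ft$. So their moduli do not depend on $\theta$, and they are the same for $G$ and $\check G$. We collect them in $u(a)$, and take for $v_\theta$ the volume of $G^\theta(\CO)$ under $\ud g$. This gives \eqref{eq:jac2}.
\end{proof}

\subsection{Equidistribution}

For a function $\tau$ on $\Theta$, let $\RJ_a^\tau$ be defined as in \eqref{eq:Ja}, with the term of $\theta$ multiplied by $\tau(\theta)$.

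\begin{pro}\label{pro:limit}
There is a function $\tau:\Theta\to\BR_{\geq0}$ with $\tau(\theta_0)>0$ such that, for all $\omega$ and $\eta$,
\[
\lim_{n\to\infty}I_n(\omega,\eta)=\int_\omega u(a)\,\RJ_a^\tau(\eta)\ud a.
\]
\end{pro}

\begin{proof}
We split the integral \eqref{eq:jac1} according to the reduction $\bar E\in\Bun(k)$ of the torsor. The stack $\Bun$ does not depend on $n$. Let $\nu(\bar E)=q^{-\dim\Bun}/|\Aut\bar E|$ be the mass of the set of lifts of $\bar E$.

First fix $\bar E$. Let $\theta$ and $\theta'$ be its gradings at $0$ and $\infty$; they are shared by all its lifts $E$. Let $\Fg'_0$ be the degree zero part for $\theta'$, and let $\pi(\bar E)\in[0,1]$ be the proportion of elements of $\Fg_0'(k)$ with invariant $\bar a'$. For large $n$, the bundle $\ad\bar E\otimes L$ has no $H^1$, even after it is twisted down by any divisor of degree at most $2M+2$. This has three consequences.
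\begin{itemize}
\item $\CM\to\Bun$ is a vector bundle near $\bar E$.
\item For each lift $E$, evaluation $H^0(\CC,\ad E\otimes L)\to\Fg_d(\CO)\times\Fg_0'(\CO)$ is surjective.
\item Invariant sections separate first order jets on $\BG_m$. The discriminant on $\Fg$ is reduced, so by Bertini's argument it has simple zeros on $\BG_m$ for all $\phi$ outside a set of measure zero.
\end{itemize}
Hence for large $n$ the contribution of $\bar E$ is exactly
\[
\nu(\bar E)\,\pi(\bar E)\int_{\Fg_d(\omega,\eta)}\Jac_\theta(X)\ud X.
\]
Define $\tau(\theta)=v_\theta\sum_{\bar E}\nu(\bar E)\pi(\bar E)$, where the sum is over the $\bar E$ with grading $\theta$ at $0$. The torsor underlying the Kostant section, for one fixed value of $n$, shows that $\tau(\theta_0)>0$. By \eqref{eq:jac2}, it remains to prove that this sum converges and that the limit can be taken term by term.

Over $\bar k$, the underlying torsor of $\bar E$ on $\BP^1$ is defined by a unique dominant cocharacter $\lambda$ (\cite{Har}). Its adjoint bundle is the sum of a trivial bundle and of line bundles of degrees $\langle\alpha,\lambda\rangle$, for $\alpha\in\Phi$. The cocharacter $\lambda$ is fixed by $\Gamma$ and $\mu_m$. By our assumption on $G$, it is therefore determined by its values on the simple roots. In what follows, the implied constants are independent of $n$ and $\lambda$.

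An equivariant vector bundle on $\BP^1_{\bar k}$ is a sum of equivariant line bundles. So the invariant part of each of its cohomology groups has $1/M$ times the total dimension, up to an error bounded in terms of the rank. This gives $\dim\Bun=O(1)$ and
\begin{align}
\dim\Aut\bar E&=\tfrac1M\textstyle\sum_{\alpha>0}\langle\alpha,\lambda\rangle+O(1),\label{eq:aut}\\
h^1(\CC_k,\ad\bar E\otimes L)&=\tfrac1M\textstyle\sum_{\alpha>0}\max(\langle\alpha,\lambda\rangle-\deg L,0)+O(1).\label{eq:h1}
\end{align}

The automorphism group of the torsor defined by $\lambda$ is an extension of the centralizer of $\lambda$ in $G$ by a unipotent group. As $p\nmid M$, its equivariant structures over $\bar k$ are classified by the conjugacy classes of splittings of an extension of $\mu_M$ by this centralizer. That extension is one of finitely many subgroups of $G\rtimes\mu_M$, so there are $O(1)$ classes. By Lang's theorem, the sum of $1/|\Aut|$ over the $k$-forms of one class is at most $(1-q^{-1})^{-\operatorname{rk}G}q^{-\dim\Aut}$. By \eqref{eq:aut},
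\begin{equation}\label{eq:mass-lambda}
\sum_{\bar E\text{ of type }\lambda}\nu(\bar E)\ll q^{-\frac1M\sum_{\alpha>0}\langle\alpha,\lambda\rangle}.
\end{equation}
In particular $\tau(\theta)$ is finite.

Suppose that $\bar E$ contributes to \eqref{eq:jac1} for a given $n$. We claim that $\langle\alpha,\lambda\rangle\leq\deg L$ for every simple root $\alpha$. If not, let $P\neq G$ be the standard parabolic subgroup whose Levi factor contains exactly the simple roots satisfying this inequality. The Harder--Narasimhan reduction of $\bar E$ gives a reduction $\bar E_P$, which is equivariant and defined over $k$. The bundle $\ad\bar E/\ad\bar E_P$ is a sum of line bundles of degree less than $-\deg L$. So the Higgs field $\bar\phi$ is a section of $\ad\bar E_P\otimes L$. The centralizer of $\bar\phi(\infty)$ then lies in the corresponding parabolic subgroup. The sum of the roots in its unipotent radical is a nonzero character fixed by $\Pi_k$. This contradicts the choice of $\bar a'$.

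The function $\Jac_\theta$ is bounded on $\Fg_d(\omega,\eta)$. There are $q^{h^0}$ Higgs fields on $\bar E$, where $h^i=h^i(\CC_k,\ad\bar E\otimes L)$, and $\dim\CM=\dim\Bun+h^0-h^1$. By Weil's formula the contribution of $\bar E$ is $\ll q^{h^1}\nu(\bar E)$. By \eqref{eq:h1}, \eqref{eq:mass-lambda} and the claim, the total contribution of the torsors of type $\lambda$ is
\[
\ll q^{-\frac1M\sum_{\alpha>0}\min(\langle\alpha,\lambda\rangle,\,\deg L)}\leq q^{-\frac1M\sum_{\alpha\text{ simple}}\langle\alpha,\lambda\rangle}.
\]
This bound is summable over $\lambda$ and independent of $n$. Each $\lambda$ corresponds to finitely many $\bar E$, so dominated convergence finishes the proof.
\end{proof}

\subsection{Determination of the constants}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Integrate \eqref{eq:fiber-ur} over the $b\in\CA^*$ with $b(0)\in\omega$, and apply Proposition \ref{pro:limit} to $G$ and to $\check G$. The set $\omega$ is arbitrary, the integrands are locally constant in $a$, and $u$ is common to both sides. So for every $a\in\Fc_r(\CO)\cap\Fc_r^\rs(F)$, the functions $\RJ_a^\tau$ and $\check\RJ_a^{\check\tau}$ factor through $\SH(a)$ and $\check\SH(a)$, and
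\begin{equation}\label{eq:almost}
\wh{\RJ_a^\tau}=c_\infty\,c(a)\,\check\RJ_a^{\check\tau}.
\end{equation}

Let $\theta\in\Theta$ be a grading such that $\Fg_d(F)$ contains a regular semisimple element; the others do not contribute to $\RJ_a$. By (P3) there is an $X\in\Fg_d(\CO)$ with regular semisimple reduction. Take $a=\chi(X)$. By Lemma \ref{lem:good}(2), the two functions in \eqref{eq:almost} are supported on $\SH^\ur(a)$ and $\check\SH^\ur(a)$. By Lemma \ref{lem:good}(1) these subgroups are annihilators of each other, so each function is constant on its subgroup. The values of $\RJ_a^\tau$ at $\inv(\theta,X)$ and at $0=\inv(\theta_0,\epsilon(a))$ are $\tau(\theta)/\vol S_a(\CO)$ and $\tau(\theta_0)/\vol S_a(\CO)$. Hence $\tau(\theta)=\tau(\theta_0)$.

It follows that $\RJ_a^\tau=\tau(\theta_0)\RJ_a$ for all $a$. The same argument gives $\check\RJ_a^{\check\tau}=\check\tau(\check\theta_0)\check\RJ_a$. So \eqref{eq:almost} becomes
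\[
\wh{\RJ_a}=c_1\,c(a)\,\check\RJ_a,\qquad c_1=c_\infty\,\check\tau(\check\theta_0)/\tau(\theta_0),
\]
with $c_1$ independent of $a$. If $\Fc_r^\rs(F)$ is not empty, then (P3) for $\theta_0$ provides an $a$ with regular reduction. For this $a$, Lemma \ref{lem:good} shows that $c_1=1$.
\end{proof}

\end{document}
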